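\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}

\title{\bf The exact range of well-posedness for the generalized Benjamin-Ono equation with quartic nonlinearity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\def\R{\mathbb{R}}
\def\C{\mathcal{C}}
\def\S{\mathcal{S}}
\def\H{\mathcal{H}}
\def\N{\mathcal{N}}
\def\D{\mathcal{D}}
\def\E{\mathcal{E}}
\def\A{\mathcal{A}}
\def\B{\mathcal{B}}
\def\U{\mathcal{U}}
\def\W{\mathcal{W}}
\def\cO{\mathcal{O}}
\def\cR{\mathcal{R}}
\def\eps{\varepsilon}
\def\px{\partial_x}
\DeclareMathOperator{\sgn}{sgn}
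\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\maketitle

\noindent{\bf Abstract.}\, We show that the equation $\partial_tu+\H\px^2u\pm u^3\px u=0$ is locally well-posed in $H^s(\R)$, for data of any size, if and only if $s\geq1/4$. In this range the flow map is analytic. Below $1/4$ uniqueness fails: for a dense set of data there are two different solutions, both of them strong limits of smooth solutions. In particular, well-posedness in the scaling invariant space, which holds for the nonlinearities $u^k\px u$ with $k\geq4$, is false for $k=3$.

\section{Introduction}

This paper concerns the real-valued solutions of the generalized Benjamin-Ono equations
\begin{equation}\label{gBO}\tag{gBO}
\partial_tu+\H\px^2u\pm u^k\px u=0,\qquad u(0,x)=u_0(x),\qquad x\in\R,
\end{equation}
where the Hilbert transform $\H$ has symbol $-i\sgn\xi$. The change of scale $u\mapsto\lambda^{1/k}u(\lambda^2t,\lambda x)$ preserves both the equation and the norm of $\dot H^{s_k}$, $s_k=1/2-1/k$. One would like to know whether the Cauchy theory reaches this index and, if it does not, where it stops.

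\vskip 0.3cm

For $k=1$, global well-posedness was obtained in $L^2$ by Ionescu and Kenig \cite{IK}, and in $H^s$, $s>-1/2$, by Killip, Laurens and Vi\c san \cite{KLV}, who use complete integrability. For $k=2$, Kenig and Takaoka \cite{KT} solved the problem in $H^{1/2}$.

\vskip 0.3cm

For $k\geq4$ the scaling index is attained. After the works of Molinet and Ribaud \cite{MR1,MR2} and the treatment of $k=4$ by Burq and Planchon \cite{BP}, Vento \cite{V2} proved local well-posedness for large data in $\dot H^{s_k}$ and in $H^s$, $s\geq s_k$. See \cite{KK} for scattering in the defocusing case.

\vskip 0.3cm

For $k=3$ we have $s_3=1/6$, whereas well-posedness is known only for $s>1/3$. This is due to Molinet and Ribaud \cite{MR1} for small data and to Vento \cite{V2} in general. It is still the range quoted in \cite{CLS}, where equations with stronger dispersion are studied. The index $1/3$ comes from the $L^3_xL^\infty_T$ estimate for the free group, and has been regarded as optimal for iteration methods (see Remark \ref{rem-V}).

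We settle this case here. The theorem of \cite{V2} extends to all $s\geq1/4$, and no further. Below $1/4$ the obstruction is not merely a loss of smoothness or of uniform continuity of the flow map. The smooth flow has no continuous extension at all, although $1/4$ lies strictly above the scaling index.

\section{Notations and main results}
\subsection{Notations}
From now on $k=3$. Multiplying $u$ by a real constant, we reduce both signs in \eqref{gBO} to
\begin{equation}\label{eq}
Lu=\px(u^4),\qquad L=\partial_t+\H\px^2=\partial_t+\px|D|,\quad D=-i\px .
\end{equation}
The free group $V(t)$ has symbol $e^{-it\xi|\xi|}$. The spectrum of a function is the support of its Fourier transform in $x$. We use smooth Littlewood-Paley projections $P_N$, $N=1,2,4,\dots$, with symbols supported in $|\xi|\leq2$ if $N=1$ and in $N/2\leq|\xi|\leq2N$ otherwise. For $N\geq2$, $P_N^+$ is the part of $P_N$ with $\xi>0$. On a time interval $I=[t_0,t_1]$ we write $L^pL^q=L^p_t(I;L^q_x)$ and
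$$\D f(t)=\int_{t_0}^tV(t-t')f(t')dt',\qquad \N(u_1,u_2,u_3,u_4)=\D\px(u_1u_2u_3u_4),\qquad T_vw=4\N(v,v,v,w).$$
The constants implied by $\lesssim$ may depend on an upper bound for $|I|$. The spaces $X^s(I)\subset\C(I,H^s)$ are defined in Section \ref{sec-lin}.

\subsection{Main results}

\begin{theorem}\label{th-ill}
Let $\phi\in\C_0^\infty(\R)$ be real, and assume that the smooth solution of \eqref{eq} with datum $\phi$ exists on $[0,T]$. Let $s_0<1/4$ and $\eta>0$. Then there are a real datum $u_0\in\bigcap_{s<1/4}H^s$ with $\|u_0-\phi\|_{H^{s_0}}<\eta$, real solutions $u^{(n)}\in\C([0,T],H^\infty)$, and two distributional solutions $u^+,u^-$ with datum $u_0$, such that for every $s<1/4$:
\begin{enumerate}[(i)]
\item $u^{(n)}(0)\to u_0$ in $H^s$;
\item each of $u^\pm$ is the limit of a subsequence of $(u^{(n)})$ in $\C([0,T],H^s\cap L^4)$;
\item $u^+(t_m)\neq u^-(t_m)$ for a sequence of times $t_m\downarrow0$.
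\end{enumerate}
\end{theorem}

On the other side of the threshold we have the following.

\begin{theorem}\label{th-well}
Let $s\geq1/4$ and let $u_0\in H^s(\R)$ be real. There exist $T>0$ and a solution $u\in X^s([0,T])$ of \eqref{eq} with datum $u_0$, unique in $X^{1/4}([0,T])$. The flow map is real analytic from a neighborhood of $u_0$ in $H^s$ to $X^s([0,T])$. The solution stays in $H^s$ as long as it exists in $H^{1/4}$. If $s>1/4$, then $T$ depends only on $s$ and $\|u_0\|_{H^s}$.
\end{theorem}

Negative times are covered by the symmetry $(t,x)\mapsto(-t,-x)$. Since $\C_0^\infty$ is dense in $H^s$ and in $\dot H^{1/6}$, we deduce:

\begin{corollary}
For $k=3$, \eqref{gBO} is locally well-posed in $H^s(\R)$ if and only if $s\geq1/4$. If $s<1/4$, there is no nonempty open subset of $H^s$ and no $T>0$ for which the smooth flow extends to a continuous map into the distributions on $(0,T)\times\R$. The same is true in $\dot H^{1/6}$, even for small data.
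\end{corollary}

\begin{remark}\label{rem-V}\rm
Theorem 2 of \cite{V1} asserts that for $k=3$ the flow map is not $\C^4$ near the origin when $s<1/3$. Theorem \ref{th-well} contradicts this assertion for $1/4\leq s<1/3$. The point concerns only the quartic Picard iterate, and can be checked on free waves. That iterate is bounded in $H^{1/4}$ by \eqref{five} below, which uses nothing beyond the $L^6$ and bilinear $L^2$ estimates.
\end{remark}

\begin{remark}\rm
The solutions $u^\pm$ conserve the $L^2$ norm and $(u^\pm)^4$ is integrable. They are of a different nature from the singular weak solutions obtained by convex integration for periodic dispersive equations, for instance in \cite{GMPR}. We claim nothing new for $k\geq4$.
\end{remark}

For Theorem \ref{th-well} we replace the maximal function by bilinear estimates, as was done for the quartic KdV equation in \cite{Gr,Tao}. As in \cite{BP,V2}, the large part of the solution is put into the linear operator. An interaction identity of the type found in \cite{PV,IT} takes the place of the gauge transform.

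The index $1/4$ has the following origin. A wave packet of frequency $N$, amplitude $1$ and width $N^{-1/2}$ has $H^s$ norm $N^{s-1/4}$ and moves at speed $2N$. While it crosses a smooth background $a$, its envelope obeys a cubic Schr\"odinger equation with coupling proportional to $a$. Such approximations were used in \cite{CCT} to disprove uniform continuity. To disprove continuity itself we combine three effects.
\begin{itemize}
\item On a long plateau where $a>0$, the modulational instability \cite{BF} amplifies a perturbation by any prescribed power of $N$. To keep the unperturbed packet from breaking up we need approximate solutions of high order, as in \cite{Gre}.
\item The packet leaves behind it a low frequency wake of size about $N^{-3/2}$, which records whether the instability has developed.
\item This wake acts as a seed for a slower packet. We choose the data so that each packet becomes unstable exactly when the next faster one does not. A finite cascade then behaves according to the parity of its length. The idea of separating even and odd levels of a lacunary cascade comes from the work of Coiculescu and Palasek \cite{CP} on the Navier-Stokes equations.
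\end{itemize}

Section \ref{sec-lin} contains the linear estimates. Theorem \ref{th-well} is proved in Section \ref{sec-well}, and Theorem \ref{th-ill} in Section \ref{sec-ill}.

\section{Linear estimates}\label{sec-lin}
\subsection{The resolution spaces}
An atom is a function $\sum_j1_{I_j}(t)V(t)f_j$, where the intervals $I_j$ form a finite partition of $I$ and $\sum\|f_j\|_{L^2}^2\leq1$. Let $U^2$ be the associated atomic space \cite{KoT,HHK}, and put $\|f\|_*=\sup\{|\iint fw|:\|w\|_{U^2}\leq1\}$.

\begin{lemma}\label{lem-U}
We have $\|u\|_{L^\infty L^2}+\|u\|_{L^6L^6}\lesssim\|u\|_{U^2}$ and $\|\D f\|_{U^2}\lesssim\|f\|_{L^1L^2}$. If $\big||\xi_1|-|\xi_2|\big|\geq\Lambda$ for all $\xi_j$ in the spectrum of $u_j$, then
\begin{equation}\label{bil}
\|u_1u_2\|_{L^2L^2}\lesssim\Lambda^{-1/2}\|u_1\|_{U^2}\|u_2\|_{U^2}.
\end{equation}
Moreover, for $R\geq2$,
\begin{equation}\label{dual}
\|\D f\|_{L^6L^6}\lesssim\|f\|_*,\qquad \|\D f\|_{U^2}\lesssim(\log R)\|f\|_*+R^{-1}\|f\|_{L^2L^2}.
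\end{equation}
\end{lemma}
\begin{proof}
The first two bounds are standard consequences of the Strichartz and Minkowski inequalities. For free waves, \eqref{bil} follows from Plancherel's theorem, since $(\xi_1,\xi_2)\mapsto(\xi_1+\xi_2,\xi_1|\xi_1|+\xi_2|\xi_2|)$ has Jacobian $2\big||\xi_1|-|\xi_2|\big|$. It then extends to atoms.

Let $F(t)=V(-t)\D f(t)$. Testing against atoms gives $\sum_j\|F(t_{j+1})-F(t_j)\|_{L^2}^2\leq\|f\|_*^2$ for every partition. The first part of \eqref{dual} follows from the embedding $V^2\subset U^6$ for continuous functions \cite[Section 2]{HHK}. Let $F_m$ be the step function obtained by freezing $F$ at the left ends of the dyadic subintervals of $I$ of generation $m$. Then $\|V(t)(F_{m+1}-F_m)\|_{U^2}\lesssim\min(\|f\|_*,2^{-m/2}\|f\|_{L^2L^2})$, and we sum over $m$.
\end{proof}

\begin{definition}
We set
\begin{gather*}
\|u\|_{W_N}=\|u\|_{L^\infty L^2}+N^{1/2}\sup_f\|u\,V(t)f\|_{L^2L^2},\\
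\|u\|_{X_N}=\|u\|_{W_N}+\|u\|_{L^6L^6}+(\log2N)^{-1}\|u\|_{U^2},
\end{gather*}
where $f$ runs over the unit vectors of $L^2$ with spectrum in $[-N/8,N/8]$. The space $X^r(I)$ consists of the $u\in\C(I,H^r)$ with $\|u\|_{X^r}^2=\sum_NN^{2r}\|P_Nu\|_{X_N}^2<\infty$.
\end{definition}

These norms are invariant under translations in $x$, and are monotone and subadditive with respect to $I$. By Lemma \ref{lem-U}, $\|P_Nu\|_{X_N}\lesssim\|P_Nu\|_{U^2}$, so that $\|V(t)f\|_{X^r}\lesssim\|f\|_{H^r}$ and $\|\D f\|_{X^r}\lesssim\|f\|_{L^1H^r}$. If $v$ has spectrum in $[-N/8,N/8]$, decomposing it into atoms gives
\begin{equation}\label{bilW}
\|uv\|_{L^2L^2}\lesssim N^{-1/2}\|u\|_{W_N}\|v\|_{U^2}.
\end{equation}

\subsection{A bilinear estimate with a transport term}

\begin{lemma}\label{lem-mor}
Let $c$ be real, with $\|c\|_{L^\infty}\leq N/4$ and $|I|\|c_x\|_{L^\infty}$ sufficiently small. Let $w\in\C(I,L^2)$ have spectrum in $[N/2,2N]$ and satisfy
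$$Lw=cw_x+f+\sum_i\mathsf k*(v_ih_i),\qquad w(t_0)=0,$$
where $\|\mathsf k\|_{L^1(\R)}\lesssim1$ and each $v_i$ has spectrum in $[-N/8,N/8]$. Then
$$\|w\|_{W_N}\lesssim\|f\|_{L^1L^2}+N^{-1/2}\sum_i\|v_i\|_{U^2}\|h_i\|_{L^2L^2}.$$
\end{lemma}
By conjugation, the same holds for negative frequencies.
\begin{proof}
Write the equation as $w_t=iw_{xx}+cw_x+F$. Let $z_t=-iz_{xx}$, with $\|z\|_{L^2}\leq1$ and spectrum in $[-N/8,N/8]$, and put $m=\int_{-\infty}^x|z|^2$. The local conservation laws for $|z|^2$ and $|w|^2$ give
$$\frac d{dt}\int m|w|^2=2\im\int\overline{zw}\,(zw)_x-\int(c|z|^2+mc_x)|w|^2+2\re\int m\bar wF.$$
The spectrum of $zw$ lies in $\xi\geq3N/8$, so the first term is at least $\frac34N\|zw\|_{L^2}^2$. The negative frequency part of a free wave is such a function $z$, and so is the conjugate of its positive frequency part. Adding the $L^2$ energy identity, we obtain
$$\|w\|_{W_N}^2\lesssim|I|\|c_x\|_{L^\infty}\|w\|_{L^\infty L^2}^2+\|wF\|_{L^1L^1}.$$
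The left side is finite by Bernstein's inequality. Finally \eqref{bilW}, applied to the translates of $v_i$, gives $\|w\;\mathsf k*(v_ih_i)\|_{L^1L^1}\lesssim N^{-1/2}\|w\|_{W_N}\|v_i\|_{U^2}\|h_i\|_{L^2L^2}$.
\end{proof}

\section{Well-posedness for $s\geq1/4$}\label{sec-well}
\subsection{Nonlinear estimates}
Consider a nonzero block $f=P_K(u_1u_2u_3u_4)$, where $u_j$ is a dyadic piece of frequency $N_j$. Arrange $K,N_1,\dots,N_4$ as $K_1\leq\dots\leq K_5=N$; then $K_4\geq N/16$. Put $K_*=K_3$ if $K_2\leq2^{-10}N$, and $K_*=K_1$ otherwise. Each of the five frequencies is thus either at most $K_*$ or comparable to $N$.

\begin{lemma}\label{lem-block}
For $0<\vartheta\leq1/8$,
\begin{equation}\label{block}
\|\D f\|_{X_K}\lesssim_\vartheta N^{-1}(K_1K_2K_3)^{1/4}K_*^{-1/8}(N/K)^\vartheta\prod_j\|u_j\|_{X_{N_j}}.
\end{equation}
\end{lemma}
\begin{proof}
We may assume that $N$ is large. We first show that
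\begin{equation}\label{five}
\|f\|_*\lesssim N^{-1}(K_1K_2K_3)^{1/4}K_*^{-1/4}\prod_j\|u_j\|_{U^2}.
\end{equation}
Split the four factors and the test function into boundedly many pieces, on each of which $|\xi|$ varies by at most $2^{-10}N$. Consider five frequencies with sum zero, and let $s_1\leq\dots\leq s_5$ be their moduli. Three of them have the same sign, so $3s_1\leq2s_5$. We can therefore apply \eqref{bil} to one pair with $\Lambda\sim N$, and the $L^6$ bound to the other three functions. This gives the constant $N^{-1/2}$, which proves \eqref{five} if $K_2>2^{-10}N$. If $K_2\leq2^{-10}N$, then $s_3\leq s_5/2+2^{-8}N$ and $s_4\geq s_5/2-2^{-8}N$. We apply \eqref{bil} to the pairs $(s_3,s_5)$ and $(s_2,s_4)$, and put the last function in $L^\infty$. The constant is now $N^{-1}K_1^{1/2}$, and \eqref{five} follows.

We always have $\|f\|_{L^2L^2}\lesssim N^{3/2}\prod\|u_j\|_{L^\infty L^2}$. Thus \eqref{five} and \eqref{dual}, with $R=N^{100}$, prove \eqref{block} whenever $(\log N)^5\lesssim K_*^{1/8}(N/K)^\vartheta$. This covers the case $K_*>2^{-20}N$. It also covers the case $K<2^{-10}N$, since then $K\leq K_*$.

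In the remaining case $K\sim N$ and $K_*\leq2^{-20}N$. Let $N_1\leq\dots\leq N_4$. Either $N_1=K_*$ and $N_2\sim N$, or $N_3=K_*$. We write $f=P_K(vh)$, where respectively
\begin{align}
v&=u_1,& \|h\|_{L^2L^2}&\leq\|u_2\|_{L^6L^6}\|u_3\|_{L^6L^6}\|u_4\|_{L^6L^6},\notag\\
v&=u_2,& \|h\|_{L^2L^2}&\lesssim N_1^{1/2}N^{-1/2}\|u_1\|_{L^\infty L^2}\|u_3\|_{U^2}\|u_4\|_{W_{N_4}}.\label{lowhigh}
\end{align}
By \eqref{bil}, $\|f\|_*\lesssim N^{-1/2}\|v\|_{U^2}\|h\|_{L^2L^2}$. By \eqref{dual} and Lemma \ref{lem-mor} with $c=0$, the norm $\|\D f\|_{X_K}$ has the same bound, up to the negligible term in \eqref{dual}. Only logarithms of $K_*$ are lost, and \eqref{block} follows.
\end{proof}

\begin{proposition}\label{prop-nl}
We have
\begin{align}
\|\N(u_1,u_2,u_3,u_4)\|_{X^r}&\lesssim\|u_4\|_{X^r}\prod_{j\leq3}\|u_j\|_{X^{1/4}}&&(-5/4<r\leq1/4),\label{nl1}\\
\|\N(u_1,u_2,u_3,u_4)\|_{X^r}&\lesssim\sum_i\|u_i\|_{X^r}\prod_{j\neq i}\|u_j\|_{X^{1/4}}&&(r\geq1/4).\label{nl2}
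\end{align}
The contribution of the blocks with $K_*\geq\Lambda$ satisfies these bounds with an extra factor $\Lambda^{-1/10}$.
\end{proposition}
\begin{proof}
Since $K_1K_2K_3\sim KN_1N_2N_3N_4/N^2$,
$$K^{1+r}N_4^{-r}(N_1N_2N_3)^{-1/4}\cdot N^{-1}(K_1K_2K_3)^{1/4}\sim(K/N)^{5/4+r}(N_4/N)^{1/4-r}.$$
For \eqref{nl2} we label the factors so that $N_4\sim N$. In both cases, for small $\vartheta$, the weighted constant of a block is $O((K/N)^\vartheta K_*^{-1/8})$. Keep the $\ell^2$ norm of one factor of frequency $\sim N$, and bound the other factors by their suprema. Given $N$ and $K_*$ there are $O(\log^42K_*)$ blocks. We sum over $K_*$, and then over $N\geq K$ by Young's inequality.
\end{proof}

\begin{lemma}\label{lem-inv}
Let $-5/4<r\leq1/4$ and $R,\Lambda\geq2$. There are $c_1=c_1(r)>0$ and an absolute $C$ with the following property. If $v$ is real and
$$\|v\|_{X^{1/4}}\leq R,\qquad\|P_{>\Lambda}v\|_{X^{1/4}}\leq c_1R^{-8},\qquad|I|\leq c_1(R\Lambda)^{-C},$$
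then $1-T_v$ is invertible on $X^r(I)$, with inverse of norm $O(R^6)$. If $v$ has spectrum in $[-2\Lambda,2\Lambda]$, this also holds for $r>1/4$, with $C=C(r)$.
\end{lemma}
\begin{proof}
By \eqref{nl1} and a Neumann series, we may assume that $v$ has spectrum in $[-2\Lambda,2\Lambda]$. By the continuity method, it suffices to bound $z=f+w$ in terms of $f$, when $w=\theta T_vz$ and $0\leq\theta\leq1$. With $c=4\theta v^3$ we have $Lw=\px(cw)+\px(cf)$, $\|c\|_{L^\infty}\lesssim R^3\Lambda$ and $\|c_x\|_{L^\infty}\lesssim R^3\Lambda^2$.

The frequencies $N\lesssim R^3\Lambda$ of $w$ contribute at most $|I|(R\Lambda)^C\|z\|_{X^r}$, by the $L^1L^2$ estimate. For $N\gg R^3\Lambda$, the difference $P_N^+\px(cw)-c\,\px P_N^+w$ is bounded in $L^2$ by $\|c_x\|_{L^\infty}\sum_{N'\sim N}\|P_{N'}w\|_{L^2}$. Decompose $\px(cf)$ as in \eqref{lowhigh} and apply Lemma \ref{lem-mor}. This gives
$$\|P_Nw\|_{W_N}\lesssim\sum_{N'\sim N}\big(R^3\|P_{N'}f\|_{W_{N'}}+|I|R^3\Lambda^2\|P_{N'}w\|_{L^\infty L^2}\big).$$
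Next, \eqref{lowhigh} involves only the $W$ norm of the high frequency factor. Hence $\|P_Nw\|_{X_N}\lesssim R^3\sum_{N'\sim N}\|P_{N'}z\|_{W_{N'}}$. Altogether $\|z\|_{X^r}\lesssim R^6\|f\|_{X^r}+|I|(R\Lambda)^C\|z\|_{X^r}$.
\end{proof}

\subsection{Existence in $H^s(\R)$, $s\geq1/4$}
Let $R$ be a large multiple of $1+\|u_0\|_{H^{1/4}}$, and let $\varrho$ be a small multiple of $R^{-8}$. Choose $\Lambda$ so that $\|P_{>\Lambda}u_0\|_{H^{1/4}}\ll R^{-6}\varrho$, and put $v=V(t)P_{\leq\Lambda}u_0$. Let $\tilde u_0$ be a complex datum with $\|\tilde u_0-u_0\|_{H^s}\ll R^{-6}\varrho$. For $u=v+z$ the equation reads
$$z=(1-T_v)^{-1}\big[V(t)(\tilde u_0-P_{\leq\Lambda}u_0)+\D\px(v^4+6v^2z^2+4vz^3+z^4)\big].$$
We have $\|\D\px v^4\|_{X^{1/4}}\lesssim T\Lambda^CR^4$. By \eqref{nl1} and Lemma \ref{lem-inv}, for $T=T(s,R,\Lambda)$ the right side is a contraction of the ball of radius $\varrho$ in $X^{1/4}$. By \eqref{nl2} the iterates $z_j$ are bounded in $X^s$, and
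$$\|z_{j+1}-z_j\|_{X^s}\leq\tfrac12\|z_j-z_{j-1}\|_{X^s}+C(u_0)\|z_j-z_{j-1}\|_{X^{1/4}}.$$
They are polynomials in $\tilde u_0$ and converge uniformly in $X^s$, so the limit is holomorphic. It is real for real data. The parameters $R,\Lambda$ can be chosen uniformly on compact subsets of $H^{1/4}$, in particular along a trajectory, which gives the persistence of regularity. They can also be chosen uniformly on bounded subsets of $H^s$ when $s>1/4$.

Let $u,\tilde u\in X^{1/4}$ be real solutions with the same datum, and let $w=u-\tilde u$. Their frequencies above a large $\Lambda$ are small in $X^{1/4}$. On a short interval $P_{\leq\Lambda}w$ is small too, because $H^{1/4}\subset L^4$. Since $(1-T_u)w$ is at least quadratic in $w$, Lemma \ref{lem-inv} and \eqref{nl1} give $w=0$ on that interval. Iterating, we obtain uniqueness, and Theorem \ref{th-well} is proved.

\section{Ill-posedness for $s<1/4$}\label{sec-ill}
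\subsection{The cascade}
Fix a smooth $\psi:\R\to[0,1]$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Let $\Xi$ solve $\Xi''=(2\psi-1)\Xi$, $\Xi(0)=\Xi'(0)=1$. On $[2,\infty)$ it is a nonzero solution of $\Xi''=-\Xi$. We can thus fix $\tau_1\in[3,7]$ with
$$c_0:=-6\,\Xi(\tau_1)\Xi'(\tau_1)I_0>0,\qquad I_0=\int_\R\psi(2|y|)^2dy.$$
For $n\geq0$ we set
\begin{gather*}
N_{n+1}=N_n^\Theta,\quad M_n=N_n^\kappa,\quad\ell_n=N_n^{\epsilon_n},\quad\alpha_n=\ell_n^{-1},\quad b_n=\ell_n^{-3},\quad\omega_n=12b_n\alpha_n^2,\\
\lambda_n=(\omega_nN_n)^{1/2},\qquad
\delta_n=\frac{c_0\,\alpha_{n+1}^4\omega_{n+1}}{\ell_{n+1}^{1/2}N_{n+1}\lambda_{n+1}}=2\ell_n^{-13/4}e^{-G_n},\qquad x_n=-\frac{2(G_n+\tau_1)}{\omega_n}.
\end{gather*}
The second expression for $\delta_n$ defines $G_n$. We have $N_{n+1}^{3/2}\leq e^{G_n}\leq\ell_{n+1}^8N_{n+1}^{3/2}$, so $G_n\sim\Theta\log N_n$.

In the powers $M_n^C$, $N_{n-1}^C$, $\ell_n^C$ below, the exponents $C$ are absolute. We choose in turn $\kappa$ small, an integer $\Theta\geq100$ large, and $\epsilon_0$ small, so that
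$$M_n^C\leq N_n^{1/1000},\qquad N_{n-1}^C+\ell_{n+1}^C\leq M_n^{1/1000}.$$
Implicit constants, and the unspecified powers of $G_n$ denoted by $G_n^*$, may depend on $\phi,T,\kappa,\Theta$ and $\epsilon_n$. They are harmless once $N_n$ exceeds a threshold depending on these quantities. We take $N_0$ large, and let $\epsilon_n\to0$, with $\epsilon_n/2\leq\epsilon_{n+1}\leq\epsilon_n$, so slowly that all the thresholds are met. We also fix a real $\Phi\in\C_0^\infty(-1,1)$ with integral $1$ and vanishing moments of orders $1,\dots,30\Theta$, and write $\Phi_\Lambda=\Lambda\Phi(\Lambda\,\cdot)$. Constants $C_j$ depend only on $j,\phi,\psi,\Phi$.

The initial background is
$$\varphi_0=\phi+\sum_{m\geq1}a_m,\qquad a_m(x)=b_m\psi(-\tau)\psi(\tau-G_m)\quad\text{with }\tau=\omega_m(x-x_m)/2.$$
The plateau $a_m$ is supported in $[x_m-4/\omega_m,-2/\omega_m]$. These intervals are disjoint and lie to the left of the support of $\phi$. Also $\|a_m\|_{H^j}\leq C_j\ell_m^{-1/3}$ and $\|a_m\|_{L^1}\leq\ell_m^3$.

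\begin{definition}
A seed of level $n$ is a real smooth function $g$, supported in $[x_{n+1},N_{n+1}]$, such that
$$\|g\|_{H^{5/4}}+N_n^{-2}\|g\|_{H^3}\leq M_n\delta_n.$$
It belongs to $\S_n^0$ if $|g|\leq\delta_n/10$ on $[x_n,0]$, and to $\S_n^1$ if $|g-\delta_n|\leq\delta_n/40$ on $[x_n,0]$. We put $\S_n=\S_n^0\cup\S_n^1$.
\end{definition}

For a real solution $u$, let $S_u(t,t')$ be the propagator of $Lw=4\px(u^3w)$. Put $\Gamma_n(t)=\min(\lambda_n^2t,G_n)$.

\begin{proposition}\label{prop-main}
For $n\geq1$ there are a real $\varphi_n\in H^\infty$ and a map $g\mapsto g'$, sending $\S_n^i$ into $\S_{n-1}^{1-i}$, with the following properties.
\begin{enumerate}[(i)]
\item The function $d_n=\varphi_n-\varphi_{n-1}$ is supported in $[x_n-1,N_n]$, and
$$\|d_n\|_{L^1\cap L^\infty}\leq\ell_n^{-1/2},\quad\|d_n\|_{H^{1/4}}\leq\ell_n,\quad\|d_n\|_{H^2}\leq N_n^2,\quad\|d_n\|_{H^j}\leq C_jN_n^{2j}\ \ (j\geq1).$$
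\item For $n\geq0$ and $g\in\S_n$, the solution $u=u_n^g$ with datum $\varphi_n+g$ exists on $[0,T]$, and for $0\leq t'\leq t\leq T$,
$$\|u(t)\|_{H^2}\leq N_n^{10},\qquad\|S_u(t,t')\|_{H^{1/4}\to H^{1/4}}\leq N_n^3e^{\Gamma_n(t)-\Gamma_n(t')}.$$
\item For $0\leq s\leq1/4$, $\|u_n^g-u_{n-1}^{g'}\|_{L^\infty(H^s\cap L^4)}\leq M_n^{-1/30}+\ell_n^CN_n^{s-1/4}$.
\item If $g\in\S_n^0$ and $\tilde g\in\S_n^1$, then $\|(u_n^g-u_n^{\tilde g})(G_n/\lambda_n^2)\|_{L^2}\geq N_n^{-1/3}$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{th-ill}]
Take $u^{(n)}=u_n^0$, which has datum $\varphi_n$. By (iii) at $t=0$ and the smallness of the seeds, $\varphi_n$ converges to some $u_0$ in every $H^s$, $s<1/4$. We have $\|u_0-\phi\|_{H^{s_0}}<\eta$ if $\epsilon_0$ is small and $N_0$ is large.

Iterating $g\mapsto g'$ from $0\in\S_n^0$ gives seeds $g_{m,n}\in\S_m^i$, $m\leq n$, with $i\equiv n-m$ modulo $2$. By (iii),
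\begin{equation}\label{tele}
\|u^{(n)}-u_m^{g_{m,n}}\|_{L^\infty(H^s\cap L^4)}\leq\sum_{j>m}\big(M_j^{-1/30}+\ell_j^CN_j^{s-1/4}\big),
\end{equation}
which tends to $0$ as $m\to\infty$. For fixed $m$, the set $\S_m$ is precompact in $L^2$. By (ii) and the $L^2$ energy estimate for differences, $\{u_m^g:g\in\S_m\}$ is precompact in $\C([0,T],H^1)$. So $(u^{(n)})$ is precompact in $\C([0,T],H^s\cap L^4)$ for all $s<1/4$.

Let $u^+$ and $u^-$ be limits along even and odd $n$ respectively. Both solve \eqref{eq} with datum $u_0$. For $s=0$ the right side of \eqref{tele} is at most $N_m^{-1}$. By (iv), $u^+$ and $u^-$ differ at each time $t_m=G_m/\lambda_m^2$, $m\geq1$.
\end{proof}

We prove Proposition \ref{prop-main} by induction. For $n=0$, the datum $\varphi_0+g$ is close to $\phi$ in $H^3$, so (ii) follows from Theorem \ref{th-well} and the usual energy estimate. From now on $n\geq1$ is fixed and is dropped from the notation, except in $x_n$ and $\delta_n$. We write $B=N_{n-1}$, $\varphi=\varphi_{n-1}$, $\eps=\lambda/N$, and
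$$\tau=\lambda^2t,\quad y=\lambda(x-x_n-2Nt),\quad\theta=Nx-N^2t,\quad x(\tau)=x_n+2\tau/\omega,\quad t_*=M/\lambda^2.$$
Thus $x=x(\tau)+y/\lambda$. Up to powers of $\ell$, we have $\lambda\approx N^{1/2}$ and $\eps\approx N^{-1/2}$.

\subsection{The envelope equation}
The envelope of the packet will solve
$$\cR_\beta(A):=A_\tau-iA_{yy}-i\beta(\tau)|A|^2A=0,\qquad\beta=\beta^g=b^{-1}(\varphi+g)(x(\tau)).$$
The definition of $\varphi_0$, property (i) and the relation $\omega/b=12\ell^{-2}$ give, for $g\in\S_n$,
\begin{equation}\label{beta}
\beta=1+h\ \text{ on }[0,G],\quad h=b^{-1}g(x(\tau))=O(\ell^{-1/4}e^{-G}),\qquad\int_G^M|\beta-\psi(\tau-G)|\,d\tau\leq\ell^{-3/2}.
\end{equation}
Let $\rho=\psi(|y|/\ell)$ and $\zeta=\psi(2|y|/\ell)$, so that $\rho=1$ on the support of $\zeta$. A long wave train with a small side band is described by
$$\tilde A_\beta=e^{i\rho^2\int_0^\tau\beta}\big(\rho+\zeta(\chi+i\chi')\cos y\big),\qquad\chi''=(2\beta-1)\chi,\quad\chi(0)=-\chi'(0)=\ell^{-1/2}.$$
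Substitution shows that $e^{-i\rho^2\int\beta}\cR_\beta(\tilde A_\beta)$ is a polynomial in $\beta,\int\beta,\chi,\chi'$. Its coefficients are supported in $|y|\leq2\ell$ and bounded with all their derivatives. Moreover,
\begin{equation}\label{struct}
\text{each term contains two factors from the list }\ \ell^{-1},\ \chi,\ \chi'.
\end{equation}
For $\beta=1$ the side band $\chi=\ell^{-1/2}e^{-\tau}$ decays. The seed will switch on the growing mode.

For a function $F$ on $[0,G]\times\R$ we write $F=\cO(r)$ if, for all $i,j\geq0$,
$$\sup_\tau\Big(\big\|\widehat{\partial_\tau^i\partial_y^jF}\big\|_{L^1}+\ell^{-1/2}\|\partial_\tau^i\partial_y^jF\|_{L^2}\Big)\lesssim G^*\eps^{-i}r,$$
where the constant and the power of $G$ may depend on $i,j$. Clearly $\cO(r)\cO(r')=\cO(rr')$.

\begin{lemma}\label{lem-right}
Let $P=\rho e^{i\tau\rho^2}$, and let $R=\cO(r)$ be supported in $|y|\leq m\ell$. There is $f=\cO(r)$, supported in $|y|\leq(m+1)\ell$, such that
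$$f_\tau-if_{yy}-2i|P|^2f-iP^2\bar f=R+\cO(r/\ell).$$
\end{lemma}
\begin{proof}
Put $f=e^{i\tau\rho^2}(v_1+iv_2)$. Derivatives falling on $\rho$ gain $\ell^{-1}$. Up to admissible errors we must therefore solve $(\partial_\tau-\mathsf M(\rho,D_y))v=\tilde R$, where $\tilde R=\cO(r)$ and
$$\mathsf M(\rho,\xi)=\begin{pmatrix}0&\xi^2\\2\rho^2-\xi^2&0\end{pmatrix},\qquad\mathsf M^2=\gamma^2,\quad\gamma^2=\xi^2(2\rho^2-\xi^2).$$
We solve backward in time on the growing modes, using the fundamental solution
$$\mathsf G(\tau,\rho,\xi)=e^{\tau\mathsf M}\Big(1_{\tau>0}-\tfrac12\big(1-\psi(G^2\gamma^2)\big)(1+\mathsf M/\gamma)\Big),$$
with $\gamma>0$ on the support of the cutoff. Where $G^2\gamma^2\geq2$, it equals $\frac12e^{-\gamma|\tau|}(\sgn\tau-\mathsf M/\gamma)$. Elsewhere we use $e^{\tau\mathsf M}=\cosh\tau\gamma+\mathsf M\gamma^{-1}\sinh\tau\gamma$. Note that for $|\xi|\geq2$ we have $|\gamma|\sim\xi^2$, and the $\rho$-derivatives of $|\gamma|$ are bounded. Hence $|\partial_\rho^j\mathsf G|\lesssim G^*$ for $|\tau|\leq G$, uniformly in $\xi$. Set
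$$v(\tau)=\int_0^G\psi(|y|/\ell-m+1)\,\mathsf G(\tau-\tau',\rho,D_y)\tilde R(\tau')\,d\tau',$$
with the functions of $y$ acting on the left. The symbol is smooth and compactly supported in $y/\ell$. By Fourier inversion in this variable, the operator is a superposition of modulations composed with bounded multipliers. So it is bounded by $G^*$ for both norms in the definition of $\cO$. Commuting it with $\partial_y$ gains $\ell^{-1}$, which gives the equation. The $\tau$-derivatives are estimated from $\partial_\tau\mathsf G=\mathsf M\mathsf G+\delta_{\tau=0}$.
\end{proof}

By \eqref{struct}, $\cR_1(\tilde A_1)=\cO(\ell^{-1})$, and $\tilde A_1=P+\cO(\ell^{-1/2})$. So each correction by Lemma \ref{lem-right} improves the residual by a factor $\ell^{-1/2}$. After $O(\Theta/\epsilon_n)$ steps we obtain a function $\mathring A$, supported in $|y|\lesssim\ell$, with
\begin{equation}\label{Aring}
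\mathring A=\tilde A_1+\cO(\ell^{-1}),\qquad\cR_1(\mathring A)=\cO(N^{-3\Theta}).
\end{equation}
For $g\in\S_n$ let $A^g$ be the solution of $\cR_{\beta^g}(A)=0$ with $A^g(0)=\mathring A(0)$. We put
$$q^g(\tau)=\|A^g(\tau)\|_{L^4}^4,\qquad\mu=\mu(g)=2\delta_n^{-1}\int_0^Gg(x(\tau))e^{-2\tau}d\tau.$$

\begin{lemma}\label{lem-env}
For each $i,j$ there is an absolute $C=C(i,j)$ such that
\begin{equation}\label{env1}
\begin{aligned}
\|y^i\partial_y^j(A^g-\mathring A)\|_{L^2}&\leq\ell^Ce^{\tau-G}&&(\tau\leq G),\\
\|y^i\partial_y^je^{-i\tau\partial_y^2}A^g\|_{L^2}&\leq\ell^C&&(\tau\leq M).
\end{aligned}
\end{equation}
For $0\leq t'\leq t\leq t_*$,
\begin{equation}\label{env2}
\int_{\lambda^2t'}^{\lambda^2t}|\beta|\,\|A^g\|_{L^\infty}^2d\tau\leq\Gamma(t)-\Gamma(t')+O(1).
\end{equation}
On $[G,G+8]$,
\begin{gather}
\|A^g-\tilde A_\beta\|_{H^1}\lesssim G^*\ell^{-1/2},\qquad(\chi,\chi')=\ell^{-3/4}\big(\mu\,(\Xi,\Xi')(\tau-G)+o(1)\big),\label{env3}\\
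\partial_\tau q^g=4I_0\ell^{-1/2}\big(\mu^2(\Xi\Xi')(\tau-G)+o(1)\big).\label{env4}
\end{gather}
\end{lemma}
\begin{proof}
On $[0,G]$ we have $\chi=\ell^{-1/2}e^{-\tau}+2\int_0^\tau\sinh(\tau-\tau')h\chi\,d\tau'$. Put $e(\tau)=\ell^{-3/4}e^{\tau-G}$. Then $\chi-\ell^{-1/2}e^{-\tau}$ and its derivative are $O(e(\tau))$, and both equal $\ell^{-3/4}(\mu+o(1))$ at $\tau=G$. With \eqref{beta}, this gives the second part of \eqref{env3}. Note also that $|h|+|\int_0^\tau h|\lesssim G\ell^{1/2}e(\tau)$.

Let $\check A=\mathring A+\tilde A_\beta-\tilde A_1$. By \eqref{struct}, $\cR_\beta(\tilde A_\beta)-\cR_1(\tilde A_1)$ and its $y$-derivatives are $O(G^*\ell^{-1/2}e(\tau))$ pointwise. The other terms of $\cR_\beta(\check A)$ are $\cR_1(\mathring A)$ and products containing both $\mathring A-\tilde A_1$ and one of $h$, $\tilde A_\beta-\tilde A_1$. They satisfy the same bound. Since the supports have length $O(\ell)$, we get $\|\cR_\beta(\check A)\|_{H^j}\lesssim G^*e(\tau)$.

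The difference $E=A^g-\check A$ vanishes at $\tau=0$ and satisfies
$$E_\tau=iE_{yy}+i\beta(|A^g|^2+|\check A|^2)E+i\beta A^g\check A\bar E-\cR_\beta(\check A).$$
Only the last two terms affect $\|E\|_{L^2}$. As long as $\|E\|_{H^1}\leq\ell^{-1/2}$, we have $|\beta A^g\check A|\leq1+\ell^{-1/3}$, so $\|E\|_{L^2}\lesssim G^*e(\tau)$. The equation for $y^i\partial_y^jE$ has the same growth rate, with sources involving fewer weights or fewer derivatives. By induction and continuity, $\|y^i\partial_y^jE\|_{L^2}\lesssim G^*\ell^ie(\tau)$. This proves \eqref{env1} and \eqref{env2} up to $\tau=G$.

On $[G,G+8]$ we have $\int|\beta|\lesssim1$, and $\cR_\beta(\tilde A_\beta)$ is $O(\ell^{-1})$ in $L^1_\tau H^1_y$. So \eqref{env3} follows from Gronwall's inequality. After $G+2$ we have $\int|\beta|\leq\ell^{-3/2}$. Hence $\|A^g\|_{H^1}^2$ remains $O(\ell)$, and \eqref{env2} holds. The second bound in \eqref{env1} follows by commuting the equation with $\partial_y$ and $y+2i\tau\partial_y$, both of which obey the Leibniz rule on $|A|^2A$.

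Finally, $\partial_\tau q^g=4\int(|A^g|^2)_y\im(\bar A^gA^g_y)\,dy$. By \eqref{env3}, the two factors are $-2\zeta\chi\sin y$ and $-\zeta\chi'\sin y$, up to errors $O(G^*\ell^{-1/2})$ in $L^2$. This gives \eqref{env4}.
\end{proof}

We now define the wake and the new seed. With $\tau=\omega(x-x_n)/2$ and $\bar g=\delta_{n-1}\psi(|x|/|x_{n-1}|)$, let
\begin{align*}
\W^g&=\frac1{2N\lambda}\px\Big[1_{\tau>0}\,\psi(2\tau/M)\big(12\alpha^2\varphi(x)^2\|\mathring A(0)\|_{L^2}^2+6\alpha^4q^g(\tau)\big)\Big],\\
g'&=\bar g+\frac{3\alpha^4}{N\lambda}\px\Big[(1-\psi(\tau))\psi(2\tau/M)(q^g-q^0)(\tau)\Big].
\end{align*}

\begin{lemma}\label{lem-seed}
If $g\in\S_n^i$, then $g'\in\S_{n-1}^{1-i}$. Moreover
\begin{equation}\label{wake1}
\|\W^g\|_{H^{-3/4}}\leq B^CN^{-3/2},\qquad\|g'-\bar g-\W^g+\W^0\|_{H^{-1}}\leq N^{-2}.
\end{equation}
\end{lemma}
\begin{proof}
Let $F$ stand for any integral in $y$ of a polynomial in $A^g,\bar A^g$ and their derivatives, with terms of degree at least four. By \eqref{env1} and the dispersive estimate, $|F|\leq\ell^C\langle\tau\rangle^{-1}$. We have schematically $\partial_\tau F=F+\beta F$, and $\partial_\tau q^g=F$. By (i), $\beta$ is bounded by $\ell^C$ in $L^\infty\cap H^{1/4}$ and by $\ell^CB^2$ in $H^2$. Since $\partial_\tau^2q^g=F+\beta F$ with $F$ Lipschitz, we obtain
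$$\|g'\|_{H^{5/4}}+B^{-2}\|g'\|_{H^3}\leq\ell^C\delta_{n-1}\leq M_{n-1}\delta_{n-1}.$$
On $[x_{n-1},0]$ we have $\tau=G+\tau_1+o(1)$. So \eqref{env4} and the definition of $\delta_{n-1}$ give
$$g'=\delta_{n-1}\big(1-\mu(g)^2+o(1)\big)\quad\text{on }[x_{n-1},0].$$
Now $|\mu|\leq1/10$ on $\S_n^0$ and $|\mu-1|\leq1/40+o(1)$ on $\S_n^1$, which proves the first claim. The first bound in \eqref{wake1} holds because multiplication by $1_{\tau>0}$ maps $H^1$ to $H^{1/4}$. The second holds because $|q^g-q^0|\leq\ell^Ce^{-G}$ for $\tau\leq2$.
\end{proof}

\subsection{Approximate solutions}
We compensate in advance for the wake of the unseeded packet, by taking as background
$$a=\varphi+\bar g-\Phi_M*\W^0,\qquad\|a-\varphi\|_{H^j}\leq C_jM^{j+1}N^{-3/2}.$$
Write $\E(U)=LU-\px(U^4)$, and let $\mathring\A=e^{i\nu\tau}\mathring A$ with $\nu=4b^3/\omega=\ell^{-4}/3$.

\begin{lemma}\label{lem-ref}
For $0\leq\tau\leq G$ there is a finite sum $U_0=a+\alpha\sum_jF_j(\tau,y)e^{ij\theta}$, with $F_{-j}=\bar F_j$, such that $\|\E(U_0)\|_{H^3}\leq N^{-2\Theta}$. The functions $F_1-\mathring\A$ and $F_j$, $|j|\neq1$, are $\cO(\eps M^C)$. The $F_j$ with $j\neq0$ are supported in $|y|\lesssim\ell$, and $F_0$ vanishes at $\tau=0$.
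\end{lemma}
\begin{proof}
Expand $U_0^4=\sum Q_je^{ij\theta}$. On $F_je^{ij\theta}$, $j\neq0$, we may replace $|D|$ by $(\sgn j)D$, with an error smaller than any power of $N$. Then $\E(U_0)=\alpha\lambda^2\sum R_je^{ij\theta}$, where $R_{-j}=\bar R_j$ and, for $j\geq1$,
\begin{equation}\label{Rj}
\begin{aligned}
R_j&=ij(j-1)\eps^{-2}F_j+2(j-1)\eps^{-1}\partial_yF_j+(\partial_\tau-i\partial_y^2)F_j-(\alpha\omega)^{-1}(ij+\eps\partial_y)Q_j,\\
R_0&=(\partial_\tau-2\eps^{-1}\partial_y+\partial_y|D_y|)F_0-(\alpha\omega)^{-1}\eps\partial_yQ_0+(\alpha\lambda^2)^{-1}\px|D|a.
\end{aligned}
\end{equation}
Multiplication by $a$ costs at most a factor $M$ in the classes $\cO$. For $j\neq0$, $R_j$ is supported in $|y|\lesssim\ell$, where $\varphi=b$. There $(\alpha\omega)^{-1}Q_1=\nu F_1+|F_1|^2F_1$, up to terms containing $a-\varphi$ or some $F_j$ with $|j|\neq1$, whose coefficients are $O(\ell^C)$.

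Start with $F_1=\mathring\A$ and $F_j=0$ for $|j|\neq1$. By \eqref{Aring} we have, with $r=\eps M^C$,
\begin{equation}\label{iter}
R_1=\cO(r),\qquad R_0=\cO(r/M),\qquad R_j=\cO(\eps^{-2}r/M)\quad(j\geq2).
\end{equation}
Assuming \eqref{iter}, we make three corrections.
\begin{itemize}
\item To $F_1$ we add the function $f_1=\cO(r)$ given by Lemma \ref{lem-right} for $-R_1$.
\item To $F_j$, $j\geq2$, we add $f_j=i\eps^2R_j/(j(j-1))=\cO(r/M)$.
\item To $F_0$ we add the solution of $(\partial_\tau-2\eps^{-1}\partial_y+\partial_y|D_y|)f_0=-R_0$, $f_0(0)=0$. The propagator is a multiplier of modulus one and each $\tau$-derivative costs $\eps^{-1}$, so $f_0=\cO(r/M)$.
\end{itemize}
Since $F_1=P+\cO(\ell^{-1/2})$, the new residuals are
$$R_1=\cO\big(r(\ell^{-1/2}+\ell^C/M+\eps M^C)\big),\qquad R_0=\cO(\eps M^Cr),\qquad R_j=\cO(\eps^{-1}r).$$
So \eqref{iter} holds with $\ell^{-1/2}r$ in place of $r$. We stop when $r\leq N^{-3\Theta}$.
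\end{proof}

We define
$$\varphi_n=a+\Phi_{N^2}*(U_0(0)-a).$$
Then $\|\varphi_n-U_0(0)\|_{H^3}\leq N^{-2\Theta}$. The packet $U_0(0)-a$ has amplitude $O(\alpha)$, width $O(\ell/\lambda)$ and frequency $O(N)$, so (i) holds. The mollification only serves to make the constants $C_j$ independent of $n$.

Next we insert the seed. Let $g\in\S_n$, $g_1=P_{\leq\lambda}g$, and
$$\bar d=b\beta^g,\qquad\A^g=e^{4i\omega^{-1}\int_0^\tau\bar d^3}A^g,\qquad p^g=2\alpha\re(\A^ge^{i\theta}).$$
Given $d(x)$ and $\A(\tau,y)$, let $Q_j$ now denote the harmonics of $(d+2\alpha\re(\A e^{i\theta}))^4$, and put
$$\U[d,\A]=d+2\re\Big(\alpha\A e^{i\theta}+\sum_{j=2}^4\frac{Q_je^{ij\theta}}{(j-1)N}\Big).$$
For $0\leq t\leq t_*$ our approximate solution is
$$U=\U^g+\psi(\tau-G+2)Y,\qquad\U^g=\U[a+g_1,\A^g],\quad\mathring\U=\U[a,\mathring\A],\quad Y=U_0-\mathring\U.$$
We use the norms $\|f\|_{r,N}=\|\langle D/N\rangle^rf\|_{L^2}$. By Lemma \ref{lem-ref},
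\begin{equation}\label{Uclose}
\|Y\|_{5,N}+\|U-\varphi-p^g\|_{5,N}\leq M^CN^{-3/4},
\end{equation}
where $Y$ is considered for $\tau\leq G$ only.

\begin{lemma}\label{lem-res}
We have $\|\E(U)\|_{3,N}\leq M^CN^{3/8}e^{\Gamma(t)-G}$ and $\|U(0)-\varphi_n-g\|_{3,N}\leq M^CN^{-5/8}e^{-G}$.
\end{lemma}
\begin{proof}
Apply \eqref{Rj} to $\U^g$, with $d=a+g_1$ and $\A=\A^g$. The terms of order $N$ cancel, by the envelope equation and the choice of the harmonics $j\geq2$. Apart from the negligible error made on $|D|$, what remains is $\px|D|d-\px d^4$ and terms of the forms
$$N(d-\bar d)\,\mathcal P\,e^{\pm i\theta},\qquad\lambda\,\mathcal P\,e^{ij\theta}.$$
Here $\mathcal P$ is a polynomial in $d,\bar d,\A,\bar\A$ and their $y$-derivatives, which vanishes with $\A$ and has coefficients $O(M^C)$. The same is true for $\mathring\U$, with $d=a$ and $\bar d=b$, up to the residual in \eqref{Aring}. Passing from $L^2_y$ to $L^2_x$ gains $\lambda^{-1/2}$.

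The function $a(x)-\varphi(x(\tau))$ and its $y$-derivatives are $O(M^C\lambda^{-1}\langle y\rangle)$. Since $H^{5/4}\subset\C^{3/4}$ and $\delta_n\leq e^{-G}$, the function $g_1(x)-g(x(\tau))$ and its $y$-derivatives are $O(Me^{-G}\lambda^{-3/4}\langle y\rangle)$. Also $\|g_1\|_{H^2}\lesssim Me^{-G}\lambda^{3/4}$. Together with \eqref{env1}, this gives
$$\|\E(\U^g)\|_{3,N}\leq M^CN^{3/8}\quad(\tau\leq M),\qquad\|\E(\U^g)-\E(\mathring\U)\|_{3,N}\leq M^CN^{3/8}e^{\tau-G}\quad(\tau\leq G).$$
The first bound settles $\tau\geq G$. For $\tau\leq G-1$,
$$\E(U)=\E(U_0)+\E(\U^g)-\E(\mathring\U)-\px\big[(\U^g+Y)^4-(\U^g)^4-(\mathring\U+Y)^4+\mathring\U^4\big].$$
Each term in the bracket contains both $Y$ and $\U^g-\mathring\U$, so it contributes $M^CN^{1/4}e^{\tau-G}$. For $G-1\leq\tau\leq G$ we use \eqref{Uclose} and $LY=\E(U_0)-\E(\mathring\U)+\px(U_0^4-\mathring\U^4)$.

At $t=0$ the two envelopes coincide, and the main error is
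$$\|g-g_1\|_{3,N}\lesssim\lambda^{-5/4}\|g\|_{H^{5/4}}+N^{-3}\|g\|_{H^3}\leq M^CN^{-5/8}e^{-G}.\qedhere$$
\end{proof}

\subsection{The solution up to time $t_*$}
We need an energy estimate with the exact growth rate $e^{\tau}$. It is obtained by a normal form correction of the energy, in the spirit of \cite{HITW}.

\begin{lemma}\label{lem-energy}
Let $0\leq r\leq3$. For $t\leq t_*$ there is a real symmetric bilinear form $\B_t$, with
$$|\B_t(f,w)|\leq M^CN^{-1/4}\|f\|_{r-1,N}\|w\|_{r,N},$$
such that if $w$ is real and $Lw=4\px(U^3w)+f$, then $E=\|w\|_{r,N}^2+\B_t(w,w)$ satisfies
$$E'\leq\big(2\lambda^2|\beta|\,\|A^g\|_{L^\infty}^2+M^CN^{7/8}\big)E+2\langle f,w\rangle_{r,N}+2\B_t(f,w).$$
\end{lemma}
\begin{proof}
Let $m(\xi)=\langle\xi/N\rangle^r$. For real $c$,
\begin{equation}\label{symb}
2\langle\px(cw),w\rangle_{r,N}=\frac i{4\pi^2}\iint\mathfrak s\;\hat c(\xi_1+\xi_2)\overline{\hat w(\xi_1)\hat w(\xi_2)},\qquad\mathfrak s=\xi_1m(\xi_1)^2+\xi_2m(\xi_2)^2,
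\end{equation}
and $|\mathfrak s|\lesssim|\xi_1+\xi_2|\,m(\xi_1+\xi_2)m(\xi_1)m(\xi_2)$. So \eqref{symb} is $O(\|\xi m\hat c\|_{L^1}\|w\|_{r,N}^2)$.

Write $4U^3=c^\flat+2\re\sum_{j=1}^3c_je^{ij\theta}$, where the $c_j$ are the harmonics of $4(\bar d+p^g)^3$, cut off smoothly to $x$-frequencies $|\eta|\leq N^{9/16}$. By \eqref{env1} and \eqref{Uclose}, $\|\xi m\hat c^\flat\|_{L^1}\leq M^CN^{3/4}$, so $c^\flat$ is harmless. The Fourier transforms of $c_j$ and $\partial_\tau c_j$ are $O(M^C)$ in $L^1$. Up to a negligible error, $c_2=\omega\beta(\A^g)^2$.

In the term $c_je^{ij\theta}$ we have $\xi_1+\xi_2=jN+\eta$, and we may assume $\xi_1\geq\xi_2$. Under the free flow the integrand oscillates with frequency $\Omega_j=\xi_1|\xi_1|+\xi_2|\xi_2|-jN^2-2N\eta$. We compute
$$\Omega_j=\begin{cases}(\xi_1-N)^2+(\xi_2-N)^2+(j-2)N^2,&\xi_2\geq0,\\
j(j-1)N^2+2(j-1)N\eta+\eta^2+2(jN+\eta)|\xi_2|,&\xi_2<0.\end{cases}$$
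For $j=1$ the first expression equals $\eta^2-2\xi_1\xi_2$. Therefore $|\Omega_j|\gtrsim N^{5/4}\langle\xi_1/N\rangle$, except in the two regions
$$j=1,\ |\xi_2|\leq N^{1/4};\qquad\qquad j=2,\ |\xi_1-N|\leq N^{3/4},\ |\xi_2-N|\leq N^{3/4}.$$
Define $\B_t$ as the part of \eqref{symb} outside these regions, with $\mathfrak s$ replaced by $i\mathfrak s/\Omega_j$, plus its conjugate. It has the stated bound, and its time derivative cancels that part. The remaining terms of the derivative contain $\lambda^2\partial_\tau c_j$, $4\px(U^3w)$ or $f$. The first two are $O(M^CN^{3/4}E)$.

The first region contributes $O(N\|c_1\|_{L^2_x}N^{1/8}E)=O(M^CN^{7/8}E)$. In the second, $\mathfrak s=2Nm(\xi_1)m(\xi_2)(1+O(N^{-1/4}))$. Let $W$ be the part of $m(D)w$ with $|\xi-N|\leq N^{3/4}$. The main contribution is $4N\re\int ic_2e^{2i\theta}\bar W^2$. As $w$ is real, $\|W\|_{L^2}^2\leq\frac12\|w\|_{r,N}^2$. So this contribution is at most $2N\|c_2\|_{L^\infty}\|w\|_{r,N}^2$, and we recall that $N\omega=\lambda^2$.
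\end{proof}

Let $u=u_n^g$ and $w=u-U$. Apply Lemma \ref{lem-energy} with $r=3$ and $f=\px(6U^2w^2+4Uw^3+w^4)-\E(U)$. Suppose that $\|w\|_{3,N}\leq N^{-9/16}$. The usual $H^3$ energy inequality, rescaled by $N$, bounds the contribution of the nonlinear terms by $M^CN^{3/2}\|w\|_{3,N}^3\leq M^CN^{15/16}E$. Since $t_*M^CN^{15/16}\leq1$, Lemma \ref{lem-res} and \eqref{env2} give $\|w\|_{3,N}\leq M^CN^{-5/8}$. By continuity, $u$ exists on $[0,t_*]$, and there
\begin{equation}\label{close}
\|u-\varphi-p^g\|_{3,N}\leq M^CN^{-5/8}.
\end{equation}
The coefficient $c=4(u^3-U^3)$ satisfies $\|\xi\langle\xi/N\rangle^{1/4}\hat c\|_{L^1}\leq M^CN^{7/8}$. So Lemma \ref{lem-energy} with $r=1/4$ also gives
\begin{equation}\label{prop1}
\|S_u(t,t')\|_{H^{1/4}\to H^{1/4}}\lesssim N^{1/4}e^{\Gamma(t)-\Gamma(t')},\qquad0\leq t'\leq t\leq t_*.
\end{equation}
At $\tau=G$, \eqref{env3} shows that $\|p^g-p^{\tilde g}\|_{L^2}\gtrsim\alpha\lambda^{-1/2}\ell^{-1/4}$ for $g\in\S_n^0$ and $\tilde g\in\S_n^1$. With \eqref{close}, this proves (iv).

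Now let $v=u_{n-1}^{g'}$. By (ii) at level $n-1$, $\|v\|_{L^\infty H^2}+\|v_t\|_{L^\infty L^2}\leq B^C$. Hence on $[0,t_*]$,
\begin{equation}\label{close2}
\|v-\varphi\|_{L^2}\leq M^CN^{-1},\qquad N^{1/4}\|u-v-p^g\|_{L^2}+\|u-v-p^g\|_{H^{1/4}}\leq M^CN^{-3/8}.
\end{equation}
Since $\|p^g\|_{H^s}\leq\ell^CN^{s-1/4}$ and $\|p^g\|_{L^4}\leq\ell^CN^{-1/8}$, (iii) holds on $[0,t_*]$.

The estimate \eqref{close2} is too weak to survive the amplification by $e^{G_{n-1}}\approx N^{3/2}$ that $v$ undergoes later. The next lemma supplies the missing accuracy at low frequency. We fix
$$\sigma=-\tfrac54+\tfrac\kappa{100}.$$

\begin{lemma}\label{lem-wake}
We have $\|(u-v-p^g)(t_*)\|_{H^\sigma}\leq B^CM^{-1/3}N^{-3/2}$.
\end{lemma}
\begin{proof}
By \eqref{close2}, the frequencies $|\xi|\geq N^{3/4}$ contribute at most $M^CN^{3\sigma/4-5/8}$, which is acceptable. So we restrict to $|\xi|\leq N^{3/4}$, where all harmonics with $j\neq0$ are negligible. In this range the definition of $\varphi_n$ and \eqref{wake1} give
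$$(u-v)(0)=-\W^g+(\W^0-\Phi_M*\W^0)+O_{H^{-1}}(N^{-2}).$$
By \eqref{wake1} again, the second term and $(V(t_*)-1)\W^g$ are acceptable errors. It remains to show that $\D\px(u^4-v^4)(t_*)$ equals $\W^g$ up to such an error.

By \eqref{close2}, replacing $u^4-v^4$ by $(\varphi+p^g)^4-\varphi^4$ costs $t_*M^CN^{-5/8}\leq M^CN^{-13/8}$ in $H^{-1}$. Only the mean $Q(\tau,y)=12\alpha^2\varphi^2|A^g|^2+6\alpha^4|A^g|^4$ then contributes. Its contribution has Fourier transform
$$\frac{i\xi}\lambda\int_0^{t_*}e^{-i(t_*-t)\xi|\xi|}e^{-i\xi(x_n+2Nt)}\hat Q(\lambda^2t,\xi/\lambda)\,dt.$$
For $N^{1/10}\leq|\xi|\leq N^{3/4}$, an integration by parts in $t$ bounds this by $M^CN^{-3/2}$, which is acceptable in $H^\sigma$. By \eqref{wake1}, $\W^g$ is acceptable in this range as well.

For $|\xi|\leq N^{1/10}$ we replace the first exponential by $1$, and $\hat Q(\tau,\xi/\lambda)$ by
$$12\alpha^2\varphi(x(\tau))^2\|\mathring A(0)\|_{L^2}^2+6\alpha^4q^g(\tau).$$
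Here we have used the conservation of $\|A^g\|_{L^2}$. The error is $O(M^CN^{-9/5})$. After the change of variable $x=x_n+2Nt$, we recognize the Fourier transform of $\W^g$, with $1_{\tau<M}$ in place of $\psi(2\tau/M)$. For $\tau\geq M/2$ we have $\varphi(x(\tau))=0$ and $q^g\leq\ell^C/\tau$. So the change of cutoff costs $\ell^CM^{-1/2}N^{-3/2}$ in $H^{-1}$.
\end{proof}

\subsection{The solution after time $t_*$}
Write $G'=G_{n-1}$ and $\Gamma'=\Gamma_{n-1}$. Note that $\|v\|_{X^1}\leq B^C$. On $I=[t_0,T]$ we use the norm
$$\|z\|_Z=\|z\|_{X^{1/4}(I)}+\sup_{t\in I}e^{G'-\Gamma'(t)}\|z\|_{X^\sigma([t_0,t])}.$$
Applying \eqref{nl1} on each $[t_0,t]$, we see that it also holds with $Z$ in place of $X^r$.

\begin{lemma}\label{lem-Z}
The operator $1-T_v$ is invertible on $Z$, with inverse of norm at most $B^C$.
\end{lemma}
\begin{proof}
Let $c=4v^3$, and let $\Pi$ be the sharp projection on $|\xi|\geq\Lambda$. We take $\Lambda=B^C$ much larger than $\|c\|_{L^\infty}+\|c_t\|_{L^\infty L^2}^2$. Let $S^\sharp$ be the propagator of $Lw=\px\Pi(cw)$ on the range of $\Pi$. Along this flow $H=\int(w|D|w-cw^2)$ is comparable to $\|w\|_{H^{1/2}}^2$, and
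$$|H'|=\Big|\int c_tw^2\Big|\lesssim\|c_t\|_{L^2}\Lambda^{-1/2}H.$$
So $S^\sharp$ is bounded on $H^{1/2}$, in both time directions. It preserves the form $\int w\,\px^{-1}\tilde w$, hence it is bounded on $H^{-3/2}$, and by interpolation on $H^\sigma$ and $H^{1/4}$. We have
$$S_v(t,t')=S^\sharp(t,t')\Pi+S_v(t,t')(1-\Pi)+\int_{t'}^tS_v(t,t'')\,\px(1-\Pi)\,c\,S^\sharp(t'',t')\Pi\,dt''.$$
The operators $1-\Pi$ and $\px(1-\Pi)c$ map $H^\sigma$ to $H^{1/4}$ with norm at most $B^C$. So (ii) at level $n-1$ gives, for $t'\leq t$ and $r\in\{\sigma,1/4\}$,
\begin{equation}\label{Sv}
\|S_v(t,t')f\|_{H^r}\leq B^C\big(\|f\|_{H^r}+e^{\Gamma'(t)-\Gamma'(t')}\|f\|_{H^\sigma}\big).
\end{equation}

Divide $I$ into at most $B^C$ intervals $I_i=[t_i,t_{i+1}]$, on each of which Lemma \ref{lem-inv} applies and $\Gamma'$ varies by at most $1$. The equation $z=f+T_vz$ can be solved on these intervals successively. The function $w=z-f$ satisfies $Lw=\px(cw)+\px(cf)$ and $w(t_0)=0$. By Lemma \ref{lem-inv} and \eqref{nl1},
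$$w(t_{i+1})=S_v(t_{i+1},t_i)w(t_i)+e_i,\qquad\|e_i\|_{H^r}\leq B^C\|f\|_{X^r(I_i)}.$$
Thus $w(t_i)=\sum_{j<i}S_v(t_i,t_{j+1})e_j$, and \eqref{Sv} yields
$$\|w(t_i)\|_{H^{1/4}}+e^{G'-\Gamma'(t_i)}\|w(t_i)\|_{H^\sigma}\leq B^C\|f\|_Z.$$
We apply Lemma \ref{lem-inv} once more on each $I_i$, and sum.
\end{proof}

For $t\geq t_*$, let $p$ be the free wave whose value at $t_*$ is $p^g(t_*)$, cut off smoothly to $\big||\xi|-N\big|\leq N/2$. The cutoff changes $p^g(t_*)$ by a negligible amount. By \eqref{env1}, $p$ and its dyadic pieces satisfy
\begin{equation}\label{pdisp}
\|p(t)\|_{L^2}\leq\ell^CN^{-1/4},\qquad\|p(t)\|_{L^\infty}\leq\ell^C(Nt)^{-1/2},\qquad\|p(t)\|_{L^2(x<Nt)}\leq\ell^CN^{-5/4}.
\end{equation}
The last bound uses the weight $y^2$. The packet has a large $H^{1/4}$ norm, but it has dispersed and moved away from $v$.

\begin{lemma}\label{lem-small}
Let $I\subset[t_*,T]$, $r\in\{\sigma,1/4\}$ and $u_1,u_2\in\{v,p\}$. Then
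$$\|\N(p,u_1,u_2,w)\|_{X^r}\leq B^CM^{-1/10}\|w\|_{X^r},\qquad\|\N(v,v,v,p)\|_{X^r}\leq B^CM^{-1/10}N^{r-1/4}.$$
\end{lemma}
\begin{proof}
For $\chi_R=1-\psi(x/R)$, the commutator $[\chi_R,\H]\px$ has norm $O(1/R)$ on $L^2$. The equation for $v$ then gives $|\frac d{dt}\int\chi_Rv^2|\leq B^C/R$. Now $\varphi$ vanishes for $x\geq B$, and $\|g'\|_{L^2}\leq N^{-1}$. Taking $R=Nt/4$, we find $\|v(t)\|_{L^2(x>Nt/2)}^2\leq B^C/N$ for $t\geq t_*$. Since $Nt\geq N^\kappa$ and the kernels of the $P_K$ decay rapidly, the same bound holds for $P_Kv$ on $x>Nt$. With \eqref{pdisp} we obtain
\begin{equation}\label{gain}
\|p\,P_Kv\|_{L^2L^2}\leq B^CN^{-1}\log N,\qquad\|p\|_{L^6L^6}\leq\ell^CM^{-1/6}N^{-1/4}.
\end{equation}

The blocks with $K_*\geq M$ are acceptable by Proposition \ref{prop-nl}. In the others, two or four of the five frequencies are comparable to $N$, and the rest are less than $M$. There are $O(\log^4N)$ such blocks. By \eqref{dual}, it suffices to improve by a factor $B^CM^{-1/6}$ the bound for $\|f\|_*$, whose constant is $N^{-1}$ for two high frequencies and $N^{-1/2}$ for four. In doing so we count $N^{-1/4}$ for each factor $p$, and $K^{-1/4}$ for a factor $P_Kv$.
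\begin{itemize}
\item If a factor $v$ has frequency $\sim N$, we gain $B^CN^{-3/4}$, because $v\in X^1$.
\item If a factor $v$ has low frequency, we pair it with $p$ and use \eqref{gain}. The product of the three other functions is estimated in $L^2L^2$, either by three $L^6$ norms, or by \eqref{bil} and Bernstein's inequality. The gain is $B^CM^CN^{-1/4}$.
\item If no factor is $v$, then three factors are $p$, and exactly one frequency is low. We pair the low function with one $p$ by \eqref{bil}, and put the rest in $L^6$. By \eqref{gain} we gain $\ell^CM^{-1/3}$.\qedhere
\end{itemize}
\end{proof}

We can now complete the induction. On $[t_*,T]$ we look for $u=v+p+z$, where
\begin{multline*}
(1-T_v)z=V(t-t_*)(u-v-p)(t_*)+\D\px\big((v+p)^4-v^4\big)\\
+(T_{v+p}-T_v)z+\D\px\big(6(v+p)^2z^2+4(v+p)z^3+z^4\big).
\end{multline*}
Recall that $e^{G'}\leq\ell^8N^{3/2}$.
\begin{itemize}
\item By \eqref{close2} and Lemma \ref{lem-wake}, the first term on the right has $Z$ norm at most $B^CM^{-1/3}$.
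\item By Lemma \ref{lem-small}, the second has $Z$ norm at most $B^CM^{-1/10}N^{\kappa/100}=B^CM^{-9/100}$, and $T_{v+p}-T_v$ has norm at most $B^CM^{-1/10}$ on $Z$.
\item By \eqref{nl1}, the last term has Lipschitz constant at most $B^CM^{-1/20}$ on the ball $\|z\|_Z\leq M^{-1/20}$.
\end{itemize}
By Lemma \ref{lem-Z} there is a solution in this ball. By Theorem \ref{th-well} it is the smooth continuation of $u$. Together with \eqref{pdisp}, this proves (iii).

It remains to prove (ii). For each $t_0\geq t_*$, the operator $T_u-T_v$ has norm at most $B^CM^{-1/20}$ on $Z$. So $(1-T_u)^{-1}$ is bounded by $B^C$ on $Z$, and hence by $B^Ce^{G'}\leq N^2$ on $X^{1/4}([t_0,T])$. This gives $\|S_u(t,t')\|_{H^{1/4}\to H^{1/4}}\lesssim N^2$ for $t_*\leq t'\leq t$. With \eqref{prop1}, we obtain the second bound in (ii). Finally, on $[t_*,T]$,
$$(1-T_u)u_x=V(t-t_*)u_x(t_*),\qquad(1-T_u)u_{xx}=V(t-t_*)u_{xx}(t_*)+12\,\N(u,u,u_x,u_x).$$
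By \eqref{close}, $\|u(t)\|_{H^r}\lesssim N^r$ for $0\leq r\leq3$ and $t\leq t_*$. Also $\|u\|_{X^{1/4}([t_*,T])}\leq B^C$. We deduce $\|u_x\|_{X^{1/4}}\lesssim N^{13/4}$ and then $\|u_{xx}\|_{X^{1/4}}\leq N^9$. This is the first bound in (ii), and the proof of Proposition \ref{prop-main} is complete.

\end{document}
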